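# Tight bounds for equivalence testing with subcube queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that equivalence of two arbitrary distributions on $\{0,1\}^n$ can be tested with $\tilde O(n^{3/4}/\varepsilon+\sqrt n/\varepsilon^2)$ subcube conditional queries. This improves the $\tilde O(n/\varepsilon^2)$ bound of Adar, Fischer and Levi, and is optimal in both parameters up to logarithmic factors. We also test whether a distribution is a product with $\tilde O(n^{3/4}/\varepsilon^2)$ queries. For both properties, this answers their question of whether $o(n)$ queries suffice.

## 1. Introduction

A *subcube* $u\subseteq\{0,1\}^n$ is obtained by fixing some coordinates. A *subcube query* to a distribution $\nu$ returns a sample from $\nu^u$, the distribution $\nu$ conditioned on $u$. If $\nu(u)=0$, we let $\nu^u$ be an arbitrary distribution on $u$, so an error signal can be treated as a fixed point of $u$. An equivalence tester queries two unknown distributions $\mu,\tau$. It must distinguish $\mu=\tau$ from $d_{\rm TV}(\mu,\tau)\ge\varepsilon$ with probability at least $2/3$.

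**Previous results.** Bhattacharyya and Chakraborty [BC] gave a tester with $\tilde O(n^2/\varepsilon^2)$ queries. Adar, Fischer and Levi [AFL] improved this to $\tilde O(n/\varepsilon^2)$ and obtained the same bound for product testing. They asked whether either bound can be made sublinear in $n$, even for fixed $\varepsilon$. To my knowledge, theirs are the best previous upper bounds.

A sublinear bound of $\tilde O(\sqrt n/\varepsilon^2)$ is known for the special case of uniformity testing [CCKLW]. Later work [A, PTXZ] treats simulation and distance estimation using prefix queries. Prefix queries alone cannot beat $\Omega(n/\log n)$, by the interval-query lower bound of [CRS].

The best lower bound for equivalence is $\Omega(n^{3/4}/\varepsilon+\sqrt n/\varepsilon^2)$. It follows from the result of Canonne, Diakonikolas, Kane and Stewart [CDKS] on pairs of product distributions. For product testing, [AFL] prove a lower bound of $\Omega(\sqrt n/\varepsilon^2)$.

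**New results.** Let $d_H^2(\mu,\tau)=1-\sum_x\sqrt{\mu(x)\tau(x)}$. The notation $\tilde O$ hides powers of $\log(n/\varepsilon)$.

> **Theorem 1.** Let $n\ge2$ and $0<\varepsilon\le1$. Given subcube access to arbitrary $\mu,\tau$ on $\{0,1\}^n$, one can distinguish $\mu=\tau$
>
> (a) from $d_{\rm TV}(\mu,\tau)\ge\varepsilon$ with $\tilde O(n^{3/4}/\varepsilon+\sqrt n/\varepsilon^2)$ queries;
>
> (b) from $d_H(\mu,\tau)\ge\varepsilon$ with $\tilde O(n^{3/4}/\varepsilon^2)$ queries.

> **Corollary 2.** For $\varepsilon$ below an absolute constant, the subcube query complexity of equivalence testing is $\tilde\Theta(n^{3/4}/\varepsilon+\sqrt n/\varepsilon^2)$.

> **Theorem 3.** With $\tilde O(n^{3/4}/\varepsilon^2)$ subcube queries, one can test whether $\mu$ is a product distribution or is $\varepsilon$-far in total variation from every product distribution.

**Idea of the proof.** Draw a sample and reveal random coordinates of it, one at a time. If $\mu$ and $\tau$ are far apart, their conditional mean vectors differ at some of the resulting subcubes. The number of samples needed to see this depends on the Frobenius norm of the conditional covariance, which we call the *noise*. The noise is small on average, but the means may differ only at the few times when it is large.

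We show that large noise forces the conditional mean to move, in expectation, during the next $\sqrt n$ steps. The tester estimates this movement from four samples and spends queries in proportion to the estimate. When $\mu=\tau$, the total movement is bounded, and so is the expected cost. When $\mu\ne\tau$, we need no cost bound, because the tester rejects if it exceeds its budget.

We must also prevent the estimate from being dominated by very rare outcomes. For this we use only coordinates that have had small variance for a long time. Coordinates whose variance became small only recently are few on average, and we test them individually.

The combination of random restrictions and mean testing comes from [CCKLW]. Lemmas 4 and 5 are a variant of the pinning lemma [M, RT]. The local test uses a standard two-sample statistic (cf. [CQ]).

## 2. Noise and movement

By padding with constant coordinates, assume $n=s^2$, where $s\ge2$ is a power of two. Set
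$$\ell=\lceil C_0\log_2(n/\varepsilon)\rceil,\qquad \delta=2^{-\ell},\qquad T=\ell n .$$
The constants in $O(\cdot)$ and $\lesssim$ are absolute and independent of $C_0$. A quantity is *negligible* if it is at most $\delta(\ell n/\varepsilon)^{O(1)}$. We choose $C_0$ last, so that negligible quantities are smaller than any inverse polynomial in $\ell n/\varepsilon$ that we need. A *dyadic* number is $2^k$ with $k\in\mathbb Z$.

For $I\subseteq[n]$, let $\langle\cdot,\cdot\rangle_I$ and $\|\cdot\|_I$ be the Euclidean inner product and norm on the coordinates in $I$. We write:

- $m^\nu(u)$ for the mean of $\nu^u$;
- $r_i^\nu(u)=\min(m_i^\nu(u),1-m_i^\nu(u))$, which bounds the variance of coordinate $i$;
- $\sigma_I^\nu(u)$ for the Frobenius norm of the $I\times I$ submatrix of the covariance of $\nu^u$.

The noise $\sigma_I$ is monotone in $I$. Writing the covariance as the Gram matrix of vectors $f_i$ gives $\sigma_I=\|\sum_{i\in I}f_if_i^\top\|_F$. By the triangle inequality, for all $I,J$,
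$$\sigma_I\le\sigma_J+\sum_{i\in I\setminus J}r_i. \tag{1}$$

A *$\nu$-path from $u$* is generated by drawing $x\sim\nu^u$ and independent uniform indices $i_1,i_2,\ldots\in[n]$. Its subcube at time $t$ is
$$u_t=\{y\in u: y_{i_k}=x_{i_k}\text{ for all }k\le t\}.$$
Generating a path costs one query. Paths start from the whole cube unless stated otherwise. The *history* at time $t$ is $(i_k,x_{i_k})_{k\le t}$. Given this history, $x\sim\nu^{u_t}$, so $m^\nu(u_t)$ is a martingale.

**Lemma 4 (noise forces movement).** Suppose $\nu(u)>0$ and $r_i^\nu(u)\le\eta$ for all $i\in I$. For a $\nu$-path from $u$ and any $k\ge s$,
$$\sigma_I^\nu(u)\le \eta s+\mathbb E\|m^\nu(u_k)-m^\nu(u)\|_I^2 .$$

*Proof.* Let $\xi$ be $x-m^\nu(u)$ with the coordinates outside $I$ set to zero. Put $\Sigma=\mathbb E\,\xi\xi^\top$ and $\sigma=\|\Sigma\|_F$. We may assume $\sigma>0$. Define
$$G=\Sigma/\sigma,\qquad \hat\xi=\frac ns\sum_{t=1}^s\xi_{i_t}e_{i_t},\qquad \Delta=\mathbb E[\xi\mid\text{history at time }k].$$
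The history determines $\hat\xi$. Given $x$, the vector $\hat\xi$ is an average of $s$ independent vectors with mean $\xi$. Hence
$$\mathbb E\langle\Delta,G\hat\xi\rangle=\mathbb E\langle\xi,G\hat\xi\rangle=\operatorname{tr}(G\Sigma)=\sigma,$$
$$\mathbb E\|G\hat\xi\|^2\le\operatorname{tr}(G^2\Sigma)+\frac ns\sum_i\Sigma_{ii}\|Ge_i\|^2\le\sigma+\eta s .$$
Now take expectations in $\|\Delta\|^2\ge2\langle\Delta,G\hat\xi\rangle-\|G\hat\xi\|^2$. ∎

**Lemma 5 (total movement).** Fix $\eta>0$ and times $t_0<t_1<\cdots$ on a $\mu$-path. Write $m^k=m^\mu(u_{t_k})$ and $r^k=r^\mu(u_{t_k})$. Let $I_k=\{i:r_i^k\le\eta\}$ and $J_k=\{i:r_i^k\le2\eta\}$. Each of the following is $O(n\log(2+1/\eta))$:
$$\text{(a) }\ \frac1\eta\sum_k\mathbb E\|m^{k+1}-m^k\|_{I_k}^2,\qquad
\text{(b) }\ \frac1\eta\sum_k\mathbb E\sum_{i\in I_k\setminus J_{k+1}}r_i^{k+1},\qquad
\text{(c) }\ \sum_k\mathbb E|I_{k+1}\setminus J_k| .$$

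*Proof.* If $\eta\ge1/2$, then (b) and (c) vanish, and (a) follows from orthogonality of martingale increments. Assume $\eta<1/2$.

For $i\in[n]$ and $c\in\{0,1\}$, consider the martingale $X_k=\mu^{u_{t_k}}(x_i\ne c)$. Put $\Delta_k=X_{k+1}-X_k$ and $z_k=(X_{k+1}+\eta)/(X_k+\eta)$. Let
$$f(z)=z-1-\ln z\ \ge\ \tfrac14\min(|z-1|,(z-1)^2).$$
Since $\mathbb Ez_k=1$, telescoping gives $\sum_k\mathbb Ef(z_k)\le\ln(1+1/\eta)$.

- If $i\in I_k$, take $c$ with $X_k\le\eta$. Then $f(z_k)\gtrsim\min(|\Delta_k|/\eta,\Delta_k^2/\eta^2)\ge\Delta_k^2/\eta$.
- If also $i\notin J_{k+1}$, then $\Delta_k\ge X_{k+1}/2>\eta$, so $f(z_k)\gtrsim r_i^{k+1}/\eta$.
- If $i\in I_{k+1}\setminus J_k$, take $c$ with $X_{k+1}\le\eta$. Then $z_k\le2/3$, so $f(z_k)\gtrsim1$.

Summing over $k$, over $i$, and over both values of $c$ gives the three bounds. ∎

## 3. Where the means differ

Define
$$d(u)=m^\mu(u)-m^\tau(u),\qquad \rho_i(u)=\min_{c\in\{0,1\}}\ \max_{\nu\in\{\mu,\tau\}}\nu^u(x_i\ne c).$$
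Each of $r_i^\mu$, $r_i^\tau$ and $|d_i|$ is at most $\rho_i$.

Let $\theta_0$ be the largest dyadic number at most $(\varepsilon^2/(200T))^2$. A *triple* consists of dyadic numbers $p\in[\theta_0,1]$, $\theta\in[\theta_0,n]$ and $w\in[1,T]$. There are $O(\ell^3)$ triples.

Fix a triple and put $P(u)=\{i:\rho_i(u)\le p\}$. A time $t<T$ on a path is *active* if
$$\tfrac12\le\frac{\tau(u_k)}{\mu(u_k)}\le2\ \text{ for all }k\le t,\qquad\text{and}\qquad\|d(u_t)\|^2_{P(u_t)}\ge\theta. \tag{2}$$
An active time is *marked* if fewer than $w$ active times precede it. Let $\beta w$ be the expected number of marked times on a $\mu$-path, so $\beta\le1$. Put
$$U=w\sqrt{\theta/n},\qquad V=\frac{w\theta}{pn},$$
and let $B$ be the least dyadic number satisfying
$$B\ge\frac{n^{3/4}}{\min(1,U,\sqrt V)}\qquad\text{and}\qquad B\ge\frac sV. \tag{3}$$

**Lemma 6.** If $d_{\rm TV}(\mu,\tau)\ge\varepsilon$, then some triple has $B\le\beta Q$, where $Q=O(\ell^6)(n^{3/4}/\varepsilon+\sqrt n/\varepsilon^2)$. If $d_H(\mu,\tau)\ge\varepsilon$, the same holds with $Q=O(\ell^3)\,n^{3/4}/\varepsilon^2$.

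*Proof.* Draw a fair sign. Follow a $\mu$-path if it is positive and a $\tau$-path otherwise. The conditional expectation of the sign given the history is the martingale
$$g_t=\frac{\mu(u_t)-\tau(u_t)}{\mu(u_t)+\tau(u_t)},\qquad g_0=0.$$
With probability at least $1/2$, independently of the sign and of $x$, all coordinates are revealed by time $T$. Thus $\mathbb E|g_T|\ge d_{\rm TV}/2$, and
$$\mathbb Eg_T^2\ge\frac14\sum_x\frac{(\mu(x)-\tau(x))^2}{\mu(x)+\tau(x)}\ge\frac{d_H^2}2 .$$
Let $\zeta$ be the minimum of $T$ and the first time $|g_t|>1/3$. Every $t<\zeta$ satisfies the ratio condition in (2). Since $|g_\zeta|\ge|g_T|/3$,
$$\mathbb E|g_\zeta|\ge d_{\rm TV}/6,\qquad \mathbb Eg_\zeta^2\ge d_H^2/18. \tag{4}$$

*One step.* Let $\Delta_t=g_{t+1}-g_t$. Condition on a history with $t<\zeta$ and on $i_{t+1}=i$. If $\rho_i=0$, then $\Delta_t=0$. Otherwise let $\pi$ be the conditional probability that $x_i=1$. Bayes' rule gives
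$$\Delta_t=\frac{1-g_t^2}{2}\cdot\frac{d_i\,(x_i-\pi)}{\pi(1-\pi)} .$$
Both signs have posterior probability at least $1/3$, so $\pi(1-\pi)\ge\rho_i/6$. Therefore, conditionally,
$$\mathbb E\Delta_t=0,\qquad\mathbb E|\Delta_t|\le|d_i|,\qquad\mathbb E\Delta_t^2\le\frac{3d_i^2}{2\rho_i}. \tag{5}$$

*Grouping the steps.* Let $I_p(t)=\{i:p/2<\rho_i(u_t)\le p\}$. Say that $t<\zeta$ has *type* $(p,\theta)$ if $\|d(u_t)\|_{I_p(t)}^2\in[\theta,2\theta)$. For a triple $(p,\theta,w)$, let $X$ be the sum of $\Delta_t\mathbf 1\{i_{t+1}\in I_p(t)\}$ over the $w$-th through $(2w-1)$-th times of type $(p,\theta)$.

The sums $X$ use disjoint parts of the increments of $g_\zeta$. An increment that belongs to none of them has $|d_i|\le\sqrt{\theta_0}$. By (5) and $|\Delta_t|\le2$, these leftover increments have total expected absolute value at most $\varepsilon^2/200$ and total expected square at most $\varepsilon^2/100$.

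Let $\gamma$ be the probability that a $w$-th time of type $(p,\theta)$ exists, and condition on the history at that stopping time. By (5) and Cauchy–Schwarz, the terms of $X$ have total expected absolute value at most $\sqrt2\,U$. Their total expected square is at most $\min(1,2\sqrt2\,U,6V)$, where the bound $1$ holds because $|g_t|\le1$. Hence
$$\mathbb E|X|\lesssim\gamma\min(1,U,\sqrt V),\qquad \mathbb EX^2\lesssim\gamma\min(1,U,V).$$
Times of type $(p,\theta)$ are active. The probability of a history under $\mu$ is $1+g_t$ times its probability here, and $1+g_t\ge2/3$ at an active time. So $\beta\ge2\gamma/3$.

*Choosing the triple.* If $d_{\rm TV}\ge\varepsilon$, then (4) gives a triple with $\gamma\alpha\gtrsim\varepsilon/\ell^3$, where $\alpha=\min(1,U,\sqrt V)$. For this triple,
$$\frac B\beta\lesssim\frac{n^{3/4}}{\gamma\alpha}+\frac{s}{(\gamma\alpha)^2},$$
which is the first claim. If $d_H\ge\varepsilon$, then (4) and orthogonality give a triple with $\gamma\alpha'\gtrsim\varepsilon^2/\ell^3$, where $\alpha'=\min(1,U,V)$. The second claim follows from $B\le2n^{3/4}/\alpha'$. ∎

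## 4. The tester

Fix $Q$ as in Lemma 6. For a triple with $B\le Q$, define the dyadic parameters
$$L=BV,\quad q=\frac{pL}s,\quad \bar p=\max\Big(p,\frac1s\Big),\quad w_0=\min(w,s),\quad\lambda=\frac{w_0}w,\quad M=\frac B{\lambda s}.$$
All of them, and their reciprocals, are at most $(\ell n/\varepsilon)^{O(1)}$. From (3) and the identity $q^2s/\theta=B^2U^2/n^{3/2}$, we get
$$M\ge1,\quad L\ge s,\quad q\ge p,\quad BL\ge ns,\quad q^2s\ge\theta,\quad M\theta w_0=qn. \tag{6}$$
It follows that $qM=q^2n/(\theta w_0)\ge1$ and $qsM\ge qB\ge pn$. Thus
$$1/q\le M,\qquad n\bar p\le qsM. \tag{7}$$

### Subroutines

**Light$(\nu,u,\eta)$** returns a set $I$ and a string $c$ such that
$$r_i^\nu(u)\le\eta\ \Longrightarrow\ i\in I\ \Longrightarrow\ \nu^u(x_i\ne c_i)\le2\eta. \tag{8}$$
If $\eta\ge1/2$, it returns $[n]$ without making queries. Otherwise it draws $O(\ell/\eta)$ samples, lets $c$ be their coordinatewise majority, and keeps the coordinates with empirical minority frequency at most $3\eta/2$. By Chernoff bounds, (8) fails with probability at most $\delta$.

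Until Section 7 we analyze an *ideal* tester, in which each call of Light is separately conditioned on satisfying (8).

**Test$(u,R,N)$** first computes $I=R\cap\mathrm{Light}(\mu,u,q)\cap\mathrm{Light}(\tau,u,q)$. It then draws $\Theta(\ell)$ independent pairs $(X,X')$. Here $X$ and $X'$ are independent, and each is the average of $N$ fresh samples from $\mu^u$ minus the average of $N$ fresh samples from $\tau^u$. It rejects if, for some $J\in\{I,\{1\},\ldots,\{n\}\}$, more than $2/3$ of the pairs have $\langle X,X'\rangle_J>0$.

If $\mu=\tau$, then $\langle X,X'\rangle_J$ is symmetric about zero, so Test rejects with probability at most $\delta$.

In general, put $\sigma=\sigma_J^\mu(u)+\sigma_J^\tau(u)$. The statistic $\langle X,X'\rangle_J$ has mean $\|d(u)\|_J^2$ and variance at most $2\sigma\|d(u)\|_J^2/N+\sigma^2/N^2$. Suppose one of the sets $J$ satisfies
$$\|d(u)\|_J>0\qquad\text{and}\qquad N\|d(u)\|_J^2\ge10\sigma. \tag{9}$$
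By Chebyshev's inequality, the statistic is then positive with probability at least $0.79$, so Test rejects with probability at least $1/2$.

**Probe$(v_0,\ldots,v_{s-1};R;F)$** considers each $k<s$ and each dyadic $N$ with $\max(1,1/q)\le N\le2^\ell$. Independently for each, it runs Test$(v_k,R,N)$ with probability $\min(1,F/(sN))$. Its expected cost is $O(\ell^2F)$.

Call a number $N_k\in[\max(1,1/q),2^{\ell-1}]$ *sufficient* for $v_k$ if Test$(v_k,R,N)$ rejects with probability at least $1/2$ for every $N\ge N_k$. Our choices of $N_k$ will be polynomially bounded, so they are automatically at most $2^{\ell-1}$.

We repeatedly use the fact that the union of independent events with probabilities $\pi_k$ has probability at least $\frac12\min(1,\sum_k\pi_k)$. If $N_k$ is sufficient for $v_k$ for each $k$ in a set $\mathcal K$, this gives
$$\Pr[\text{Probe rejects}]\gtrsim\min\Big(1,\frac Fs\sum_{k\in\mathcal K}\frac1{N_k}\Big). \tag{10}$$

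### One round

1. Draw a $\mu$-path $(u_t)$, called the *main path*.

2. For $j=0,\ldots,\lceil T/L\rceil$, compute
$$A_j=\mathrm{Light}(\mu,u_{jL},16\bar p),\qquad A_j'=\mathrm{Light}(\mu,u_{jL},4\bar p).$$
Let $\bar A_j=A_{j-\ell}\cap\cdots\cap A_{j-1}$ if $j\ge\ell$, and $\bar A_j=\emptyset$ otherwise.

3. For $a\in\{0,s,\ldots,T-s\}$, *block $a$* consists of the times $a,\ldots,a+s-1$. Process each block independently with probability $\lambda$. To process block $a$, put $j=\lfloor a/L\rfloor$ and compute
$$D_a=\mathrm{Light}(\mu,u_a,16q),\qquad D_a'=\mathrm{Light}(\mu,u_{a+s},4q),$$
$$R_a=\bar A_j\cap D_a,\qquad K_a=|A_{j+1}'\setminus\bar A_j|+|D_a'\setminus D_a| .$$
Then do both of the following.

   **(i)** Run Probe$(u_a,\ldots,u_{a+s-1};R_a;MK_a/L)$.

   **(ii)** For each $\nu\in\{\mu,\tau\}$, repeat the following independently $M$ times. Draw a fresh $\nu$-path $v_0,\ldots,v_{2s}$ from $u_a$, called a *$\nu$-branch*. Draw $y,y'\sim\mu^{u_a}$ and $z,z'\sim\nu^{v_{2s}}$ independently. Put
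$$S=\langle z-y,\,z'-y'\rangle_{R_a},$$
and run Probe$(v_0,\ldots,v_{s-1};R_a;1+|S|/(qs))$.

The round rejects if any call of Test rejects.

For the analysis, imagine that $D_a$ and $D'_a$ are generated for every block, but paid for only if the block is processed. Let $\mathcal F_t$ consist of the history of the main path at time $t$, together with the Light outputs defining $A_j,A_j',D_a,D_a'$ that are computed at $u_0,\ldots,u_t$. Given $\mathcal F_t$, the main path continues as a $\mu$-path from $u_t$. The set $R_a$ is $\mathcal F_a$-measurable. Given $\mathcal F_\infty$, different blocks behave independently.

## 5. The cost when $\mu=\tau$

**Proposition 7.** If $\mu=\tau$, a round makes $O(\ell^5B)$ queries in expectation.

*Proof.* Steps 1 and 2 cost $O(\ell s(T/L+2))$, which is $O(\ell^2B)$ by (6). Since $1/q\le M$ and $\lambda M=B/s$, Step 3 has expected cost
$$O\Big(\frac{\ell^2B}s\Big)\sum_a\Big(1+\frac{\mathbb EK_a}L+\frac{\mathbb E|S_a|}{qs}\Big),$$
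where $S_a$ is the statistic of one branch from $u_a$. There are $\ell s$ blocks. It therefore suffices to show
$$\sum_a\mathbb EK_a\lesssim\ell^3sL\qquad\text{and}\qquad\sum_a\mathbb E|S_a|\lesssim\ell qn.$$
We drop the superscript $\mu$.

*The counts $K_a$.* If $i\in D_a'\setminus D_a$, then $r_i(u_a)>16q$ and $r_i(u_{a+s})\le8q$. Lemma 5(c) gives $\sum_a\mathbb E|D_a'\setminus D_a|\lesssim\ell n\le\ell sL$.

For each gap $g\in\{2,\ldots,\ell+1\}$, apply Lemma 5(c) with $\eta=8\bar p$ to each residue class of $j$ modulo $g$. This gives
$$\sum_{j\ge\ell}\mathbb E|A_{j+1}'\setminus A_{j+1-g}|\lesssim g\ell n.$$
Sum over $g$, and use the trivial bound $n$ for each $j<\ell$. We get $\sum_j\mathbb E|A_{j+1}'\setminus\bar A_j|\lesssim\ell^3n$. Each $j$ serves at most $L/s$ blocks, which proves the first bound.

*The statistics $S_a$.* Given $\mathcal F_a$ and the branch, the vectors $z-y$ and $z'-y'$ are independent and identically distributed. So the conditional second moment of $S_a$ is the squared Frobenius norm of their second-moment matrix on $R_a$.

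Put $I_t=\{i:r_i(u_t)\le32q\}$ and $J_t=\{i:r_i(u_t)\le64q\}$. We have $R_a\subseteq I_a$, and $(u_a,v_{2s})$ has the same law as $(u_a,u_{a+2s})$. The triangle inequality and (1) give
$$\mathbb E|S_a|\le\mathbb E\Big[\|m(u_{a+2s})-m(u_a)\|_{I_a}^2+\sigma_{J_a}(u_a)+\sigma_{J_{a+2s}}(u_{a+2s})+\sum_{i\in I_a\setminus J_{a+2s}}r_i(u_{a+2s})\Big].$$
The first and last terms sum over $a$ to $O(\ell qn)$, by Lemma 5(a,b) applied to even and odd blocks separately. For the middle terms, Lemma 4 gives
$$\mathbb E\sigma_{J_t}(u_t)\le64qs+\mathbb E\|m(u_{t+s})-m(u_t)\|_{J_t}^2 .$$
By Lemma 5(a), these also sum to $O(\ell qn)$. ∎

## 6. The probability of rejection

We first show that the statistic $S$ is essentially bounded. This is the purpose of Step 2. Put $h=128\ell n\bar p$, and define
$$\chi_a=\mathbf 1\Big\{\tfrac12\le\frac{\tau(u_a)}{\mu(u_a)}\le2\Big\}\sum_{\nu\in\{\mu,\tau\}}\Pr\big[\,|S|>2h\text{ on a $\nu$-branch from }u_a\ \big|\ \mathcal F_a\big].$$

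**Lemma 8.** For all $\mu,\tau$ and every block $a$, we have $\mathbb E\chi_a\lesssim\ell\delta$.

*Proof.* Let $j=\lfloor a/L\rfloor$. If $j<\ell$, then $R_a=\emptyset$ and $S=0$. Assume $j\ge\ell$.

For $j-\ell\le k<j$, let $c^k$ be the string returned with $A_k$, and put $W_k(y)=|\{i\in A_k:y_i\ne c_i^k\}|$. Let $G_k$ be the event that at most $64\bar pL$ of the main-path steps $t\in(kL,(k+1)L]$ have $i_t\in A_k$ and $x_{i_t}\ne c^k_{i_t}$. Then $G_k\in\mathcal F_{(k+1)L}\subseteq\mathcal F_a$.

By (8) and Markov's inequality, $\Pr[G_k\mid\mathcal F_{kL}]\ge1/2$. Hence some $G_k$ holds, except with probability at most $2^{-\ell}=\delta$.

Fix $\nu\in\{\mu,\tau\}$. Consider the experiment in which the main path is a $\nu$-path, while the Light calls are still made to $\mu$. Given $x$ and $\mathcal F_{kL}$, the count defining $G_k$ is binomial with mean $LW_k(x)/n$. If $W_k(x)>h$, this mean exceeds $128\ell\bar pL$. Since $\bar pL\ge1$, a Chernoff bound shows that $G_k$ then has probability at most $\delta$. Given $\mathcal F_a$ we have $x\sim\nu^{u_a}$, so in this experiment
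$$\mathbb E\big[\mathbf 1_{G_k}\,\nu^{u_a}(W_k>h)\big]=\Pr[G_k\text{ and }W_k(x)>h]\le\delta .$$
On the ratio event in the definition of $\chi_a$, the actual law of $\mathcal F_a$ is at most twice its law in this experiment. Restricted to that event, the same expectation under the actual law is therefore at most $2\delta$.

Finally, on the ratio event and given $\mathcal F_a$, each of $y,y',z,z'$ has marginal law $\mu^{u_a}$ or $\tau^{u_a}$. If all four satisfy $W_k\le h$, then, since $R_a\subseteq A_k$,
$$|S|\le\|z-y\|_{R_a}\|z'-y'\|_{R_a}\le2h.$$
A union bound over $k$ and the four samples finishes the proof. ∎

**Proposition 9.** For all $\mu,\tau$, a round rejects with probability at least $\Omega(\beta/\ell)$ minus a negligible quantity.

*Proof.* Call a marked time $t$ in block $a$ *old* if $\|d(u_t)\|^2_{P(u_t)\cap R_a}\ge\theta/2$, and *young* otherwise. Both events are $\mathcal F_t$-measurable. There are at most $w$ marked times in total, and at most $w_0$ in any block. At least one of the two kinds has expected count at least $\beta w/2$.

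**Case 1: the expected number of young times is at least $\beta w/2$.** We use step (i).

For a young time $t$ in block $a$, let $\kappa_t=|P(u_t)\setminus R_a|$. Some $i\in P(u_t)\setminus R_a$ has $d_i^2\ge\theta/(2\kappa_t)$, and this coordinate has variance at most $p$ under both distributions. Put $N_t=40p\kappa_t/\theta$. Since $|d_i|\le p$, we have $N_t\ge20/p\ge\max(1,1/q)$. By (9) with $J=\{i\}$, the number $N_t$ is sufficient for $u_t$.

By (6), $M\theta/(Lsp)=1/w_0$. So, given $\mathcal F_\infty$, (10) shows that block $a$ is processed and rejects with probability
$$\gtrsim\lambda\min\Big(1,\frac1{w_0}\sum_{t}\frac{K_a}{\kappa_t}\Big)\ \ge\ \frac1w\sum_{t}\min\Big(1,\frac{K_a}{\kappa_t}\Big),$$
where $t$ ranges over the young times in the block. The right-hand sides sum over all blocks to at most $1$. Hence, writing $a(t)$ for the block containing $t$,
$$\Pr[\text{reject}]\gtrsim\frac1w\,\mathbb E\sum_{t\text{ young}}\min\Big(1,\frac{K_{a(t)}}{\kappa_t}\Big). \tag{11}$$

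Now condition on $\mathcal F_t$ with $t$ young, and take $i\in P(u_t)\setminus R_a$. By the martingale property and Markov's inequality, at any fixed later time we have $r_i^\mu\le4p$ with probability at least $3/4$. Apply this at time $(j+1)L$ if $i\notin\bar A_j$, and at time $a+s$ otherwise, in which case $i\notin D_a$. By (8), $i$ is counted in $K_a$ with probability at least $3/4$.

Thus $\mathbb E[\min(K_a,\kappa_t)\mid\mathcal F_t]\ge3\kappa_t/4$, and the right side of (11) is at least $3\beta/8$.

**Case 2: the expected number of old times is at least $\beta w/2$.** We use step (ii).

Fix a block $a$, condition on $\mathcal F_a$, and write $R=R_a$. Let $e_a\le w_0$ be the conditional expected number of old times in the block. Suppose $e_a>0$, so that $\tau(u_a)/\mu(u_a)\in[1/2,2]$. Write $\mathbb E_\nu$ for expectation over a $\nu$-branch and its four samples.

Call a branch history $\omega$ of length $k<s$ *old* if appending it to the main history at time $a$ would make $a+k$ an old time. Let $v$ be its last subcube. Its probability on a $\nu$-branch is $\Pr_\nu(\omega)=n^{-k}\nu(v)/\nu(u_a)$. By (2) and the definition of $e_a$,
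$$\Pr\nolimits_\tau(\omega)\ge\tfrac14\Pr\nolimits_\mu(\omega),\qquad\sum_{\omega\text{ old}}\Pr\nolimits_\mu(\omega)=e_a. \tag{12}$$

*The number of samples needed.* For an old history, put
$$I(v)=\{i\in R:\ r_i^\mu(v),r_i^\tau(v)\le2q\},\qquad\Lambda(v)=\theta+qs+\sigma^\mu_{I(v)}(v)+\sigma^\tau_{I(v)}(v).$$
By (8), the set $I$ computed in Test$(v,R,N)$ satisfies $P(v)\cap R\subseteq I\subseteq I(v)$. By (6), $\Lambda(v)/\theta\ge\max(1,1/q)$. So (9) shows that $20\Lambda(v)/\theta$ is sufficient for $v$. By (10), the Probe on a branch rejects with probability $\gtrsim\min(1,Y)$, where
$$Y=\frac{qs+|S|}{qn}\sum_{k}\frac\theta{\Lambda(v_k)}$$
and $k$ ranges over the lengths of the old initial histories of the branch.

*The mean of $Y$.* Given the whole branch, $S$ has mean $\|m^\nu(v_{2s})-m^\mu(u_a)\|_R^2$. At least $s$ steps remain after an old history $\omega$. Martingale orthogonality and Lemma 4 give
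$$\mathbb E_\nu[S\mid\omega]\ge\|m^\nu(v)-m^\mu(u_a)\|_R^2+\sigma^\nu_{I(v)}(v)-2qs .$$
Summed over the two choices of $\nu$, the squared norms contribute at least $\|d(v)\|_R^2/2\ge\theta/4$. Thus $\sum_\nu\mathbb E_\nu[\,qs+|S|\mid\omega]$ is at least $\theta/4+\sum_\nu\sigma^\nu_{I(v)}(v)-2qs$. It is also at least $2qs$. Adding twice the second bound to the first shows that it is at least $\Lambda(v)/12$. With (12) and (6),
$$\mathbb E_\mu Y+\mathbb E_\tau Y\ge\frac{\theta e_a}{48qn}=\frac{e_a}{48Mw_0}. \tag{13}$$

*The size of $Y$.* Since $\Lambda\ge qs$, (6) and (7) give
$$Y\le\frac{qs+|S|}{qsM}\le1+\frac{|S|}{n\bar p}.$$
So $Y\le1+s$ always, and $Y\le257\ell$ whenever $|S|\le2h$. Consequently,
$$\min(1,Y)\ge\frac Y{257\ell}-(1+s)\mathbf 1\{|S|>2h\}.$$
The $2M$ branches are independent. By (13) and $e_a\le w_0$, block $a$ is processed and rejects in step (ii) with probability
$$\gtrsim\lambda\min\Big(1,M\sum_\nu\mathbb E_\nu\min(1,Y)\Big)\ \ge\ \frac{c\,e_a}{\ell w}-M(1+s)\chi_a,$$
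where $c=1/(48\cdot257)$. The resulting lower bound is trivial when $e_a=0$. It also holds given $\mathcal F_\infty$, because step (ii) depends on the main path only through $\mathcal F_a$.

*Combining the blocks.* Put $Z=\sum_ae_a/w$, so that $\mathbb EZ\ge\beta/2$. By conditional independence of the blocks and Lemma 8, the round rejects with probability at least $\Omega(1/\ell)\cdot\mathbb E\min(1,Z)$, minus a negligible quantity.

A path has at most $w$ old times, so $\mathbb E[\sum_{b\ge a}e_b\mid\mathcal F_a]\le w$. Hence
$$\mathbb EZ^2\le\frac2{w^2}\sum_a\mathbb E\Big[e_a\sum_{b\ge a}e_b\Big]\le2\,\mathbb EZ.$$
Since $\min(1,Z)\ge Z/4-Z^2/64$, we conclude that $\mathbb E\min(1,Z)\gtrsim\beta$. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Take $Q$ from the relevant part of Lemma 6. For every triple with $B\le Q$, run $\lceil C_1\ell Q/B\rceil$ independent rounds. Reject if a round rejects, or if the total number of queries is about to exceed $C_2\ell^9Q$. Otherwise accept. Here $C_1$ and then $C_2$ are sufficiently large absolute constants. The query bound holds by construction.

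At most $C_2\ell^9Q$ calls of Light make any queries. So the acceptance probabilities of the real and ideal testers differ negligibly, and it suffices to analyze the ideal tester.

Suppose $\mu=\tau$. By Proposition 7, the expected cost without the cap is $O(\ell^9Q)$. The cap is therefore reached with probability at most $1/10$. The probability that some Test rejects before the cap is negligible.

Suppose instead that the distributions are $\varepsilon$-far. By Lemma 6, some triple has $B\le\beta Q\le Q$. In particular $\beta\ge1/Q$, so the negligible term in Proposition 9 can be absorbed. Each round for this triple rejects with probability $\Omega(B/(\ell Q))$. Hence one of them rejects with probability at least $9/10$. The cap can only increase the probability of rejection. ∎

**Proof of Corollary 2.** The upper bound is Theorem 1(a). For the lower bound we use the following result of [CDKS]: for $\varepsilon$ below an absolute constant, testing equivalence of two unknown product distributions on $\{0,1\}^n$ requires $\Omega(\max(n^{3/4}/\varepsilon,\sqrt n/\varepsilon^2))$ ordinary samples.

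We may assume that the two distributions have full support. Indeed, flip each sampled bit independently with probability $\varepsilon/(4n)$. This preserves equality and the product structure, and it reduces the distance by at most $\varepsilon/2$. A subcube query to a product distribution with full support can be simulated by drawing one ordinary sample and overwriting the fixed coordinates. The lower bound therefore applies to subcube queries. ∎

**Proof of Theorem 3.** We use a theorem of Harrow and Montanaro [HM, Theorem 1 and Lemma 2]. Let $\psi\in(\mathbb C^2)^{\otimes n}$ be a unit vector whose largest squared overlap with a product unit vector is $1-\eta$. For $A\subseteq[n]$, view $\psi$ as a matrix across the cut $(A,A^c)$, and let $\Pi_A$ be the sum of the fourth powers of its singular values. Their theorem states that, for uniformly random $A$,
$$\mathbb E\,\Pi_A\le1-\tfrac{11}{512}\eta .$$

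Suppose $\mu$ is $\varepsilon$-far from every product distribution, and take $\psi=\sqrt\mu$. For a product unit vector $\phi$, the distribution $\nu=|\phi|^2$ is a product, and
$$|\langle\psi,\phi\rangle|^2\le\Big(\sum_x\sqrt{\mu(x)\nu(x)}\Big)^2\le1-d_{\rm TV}(\mu,\nu)^2.$$
Thus $\eta\ge\varepsilon^2$.

Let $\tau_A=\mu_A\otimes\mu_{A^c}$ be the product of the two marginals, and put $h_A=d_H^2(\mu,\tau_A)$. The vector $\sqrt{\tau_A}$ has rank one across the cut. So the top singular value of $\psi$ is at least $1-h_A$, and $\Pi_A\ge1-4h_A$. It follows that $\mathbb Eh_A\ge\varepsilon^2/200$. Hence some dyadic $\gamma\in[\varepsilon^2/800,1]$ satisfies
$$\Pr[h_A\ge\gamma]\gtrsim\frac{\varepsilon^2}{\gamma\log(2/\varepsilon)}.$$

For each dyadic $\gamma$ in this range, draw $\Theta(\gamma\log(2/\varepsilon)/\varepsilon^2)$ random sets $A$. For each set, run Theorem 1(b) on $(\mu,\tau_A)$ with distance parameter $\sqrt\gamma$. Amplify these tests so that all are correct with probability at least $9/10$, and reject if any of them rejects.

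If $\mu$ is a product, then $\tau_A=\mu$ for every $A$. If $\mu$ is far, then with probability at least $9/10$ some sampled set has $h_A\ge\gamma$ for its value of $\gamma$. A subcube query to $\tau_A$ is simulated by two queries to $\mu$, one for each side of the cut. The total cost is $\tilde O(n^{3/4}/\varepsilon^2)$. ∎

**Remarks.** The binary encoding of [AFL] extends Theorem 1 to distributions on $\prod_i\Omega_i$, in their model where one may condition on any product of subsets. The dimension $n$ is replaced by $\sum_i\lceil\log_2|\Omega_i|\rceil$. The logarithmic factors have not been optimized. For product testing, a gap remains between Theorem 3 and the $\Omega(\sqrt n/\varepsilon^2)$ lower bound of [AFL].
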